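# The number of convex lattice polygons of given area

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(A)$ be the number of convex lattice polygons of area $A$, up to affine automorphisms of $\mathbb Z^2$. Arnold, and Bárány and Pach, showed that $\log N(A)$ has order $A^{1/3}$. Bárány asked whether $A^{-1/3}\log N(A)$ converges, and to what. We prove that $\log N(A)=cA^{1/3}+O(\log A)$, with an explicit formula for $c=7.3028\ldots$. Because the Riemann zeta function has non-real zeros, $c$ is strictly larger than the value $(324\,\zeta(3))^{1/3}$ suggested by the affine isoperimetric inequality. Almost all polygons of area $A$ have lattice width of order $A^{1/3}$. We also solve the corresponding problems of Liu and Zong for centrally symmetric polygons and for polygons with a given number of lattice points.

## 1. Introduction

### The problem

A *polygon* is a two-dimensional convex polygon with vertices in $\mathbb Z^2$. Two polygons are *equivalent* if an affine automorphism of $\mathbb Z^2$ maps one onto the other. Let $N(A)$ be the number of equivalence classes of area $A$.

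In 1980 Arnold [1] proved $A^{1/3}\ll\log N(A)\ll A^{1/3}\log A$. Bárány and Pach [7] removed the logarithm, so that
$$\log N(A)\asymp A^{1/3}.$$
The order of magnitude is also known in higher dimensions [9, 5]. Bárány [4] asked whether $A^{-1/3}\log N(A)$ has a limit, and for its value; see [16, Remark 2].

Liu and Zong [16] proved the same order of magnitude for centrally symmetric polygons and for polygons with a given number of lattice points. They asked for the corresponding limits [16, Remark 2 and Problem 1]. To our knowledge, none of these limits was known to exist.

There is a natural candidate for the first limit. Bárány [3] found the logarithmic asymptotics of the number of polygons in a large dilate of a fixed convex body, in terms of affine perimeter. Among bodies of area $A$, ellipses give the largest count, namely $\exp((c_0+o(1))A^{1/3})$, where
$$c_0=(324\,\zeta(3))^{1/3}=7.302810\ldots$$
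This gives a lower bound for the number of classes of area at most $A$. We show that the limit exists and is not $c_0$.

### Results

Let $\varphi$ be Euler's function, and put
$$g(y)=-\log(1-e^{-y}),\qquad G(u)=\sum_{q\ge1}\varphi(q)\,g(qu).$$
The function $G$ is a decreasing bijection of $(0,\infty)$. Let $U$ be its inverse, and define
$$J(b)=\int_{-b}^{b}U(b^2-x^2)\,dx,\qquad J_*=\sup_{b>0}J(b),\qquad c=(54\,J_*^2)^{1/3}.$$
We will see that the set $\mathcal B=\{b:J(b)=J_*\}$ is finite and nonempty.

We treat three notions of *size* together: the area, the number of lattice points, and the number of interior lattice points. Fix one of them. Let $N(A)$ count the classes of size $A$, and let $N^*(A)$ count those that are symmetric about a lattice point. The *admissible* values of $A$ are as follows.

- For the area, $A\in\frac12\mathbb N$ for $N$, and $A\in\mathbb N$ for $N^*$.
- For the other two sizes, $A\in\mathbb N$ for $N$, and $A$ is odd for $N^*$.

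**Theorem 1.** For each of the three sizes, as $A\to\infty$ through admissible values,
$$\log N(A)=cA^{1/3}+O(\log A),\qquad \log N^*(A)=\tfrac c2A^{1/3}+O(\log A).$$

**Theorem 2.** We have $c_0<c<c_0+2\cdot10^{-5}$.

The *lattice width* of a polygon is the least length of its image under a nonzero integer linear form. For $b>0$ let $y_b$ be the continuous concave function on $[-b,b]$ with
$$y_b(\pm b)=0,\qquad y_b''(x)=U'(b^2-x^2),$$
and let $K_b=\{(x,y):|x|\le b,\ |y|\le y_b(x)\}$.

**Theorem 3.** Let the size be the area, and put $n=(2A/J_*)^{1/3}$. For every $\varepsilon>0$ there is $\delta>0$ such that, for large $A$, all but $e^{-\delta n}N(A)$ classes of area $A$ contain a polygon $P$ with these properties:

1. The horizontal extent of $P$ equals its lattice width.
2. The image of $P$ under $(x,y)\mapsto(x/n,y/n^2)$ is within Hausdorff distance $\varepsilon$ of $K_b$ for some $b\in\mathcal B$.

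Thus a typical polygon has dimensions of order $A^{1/3}\times A^{2/3}$. The bodies $K_b$ are not ellipses, because $y_b''(x)\sim-1/(b^2-x^2)$ near $\pm b$.

All three theorems are unconditional. We do not prove that $\mathcal B$ is a single point.

### Method

The starting point is the Boltzmann model, in which primitive vectors receive independent geometric multiplicities and a local normal approximation converts probabilities into counts. It goes back to Sinai [19]; see also [2, 20]. Bárány, Bureaux and Lund [6] and Buffière and Marchal [12] use it to study the shape and fluctuations of zonotopes and polygons with prescribed endpoints or bounding box.

Those constraints are linear in the multiplicities. Area is quadratic, and it does not confine a polygon to a bounded range of shapes. We therefore adapt the model in two ways. For the upper bound, its parameter depends on the *position* reached so far. For the lower bound, it depends on the *slope*.

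Two earlier results suggested the form of the answer. Bárány and Tokushige [8] found that lattice polygons of minimal area with a given number of vertices are very elongated. The zeros of $\zeta$ are known to enter lower-order terms in the enumeration of convex chains and zonotopes [11, 13, 10]. Here they affect the leading constant.

## 2. The function $J$

Put $\kappa=\zeta(3)/\zeta(2)$, so that $c_0=(54\pi^2\kappa)^{1/3}$. Expanding $g$ gives
$$G(u)=\sum_{k\ge1}\frac1k\sum_{q\ge1}\varphi(q)e^{-kqu}.$$
So $G$ is a power series in $e^{-u}$ with positive coefficients and first term $e^{-u}$. In particular $G$ is convex, and $U(y)+\log y$ is real analytic on $[0,\infty)$.

The sum $\sum_q\varphi(q)e^{-qu}$ is at most $\sum_q qe^{-qu}\le u^{-2}$. It is asymptotic to $u^{-2}/\zeta(2)$ as $u\to0$, because $\sum_{q\le Q}\varphi(q)\sim Q^2/(2\zeta(2))$. Hence $G(u)\le\zeta(3)u^{-2}$ and $G(u)\sim\kappa u^{-2}$. Equivalently,
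$$U(y)\le\sqrt{\zeta(3)/y},\qquad U(y)\sim\sqrt{\kappa/y}\quad(y\to\infty).$$
The formula
$$J(b)=b\int_{-1}^1U\big(b^2(1-\xi^2)\big)\,d\xi \tag{2.1}$$
now shows that $J$ is real analytic on $(0,\infty)$. By dominated convergence,
$$J(0+)=0,\qquad J(\infty)=\pi\sqrt\kappa. \tag{2.2}$$

We will use the Mellin transform
$$\Phi(z)=\int_0^\infty G(u)u^{z-1}du=\Gamma(z)\frac{\zeta(z+1)\zeta(z-1)}{\zeta(z)}\qquad(\Re z>2). \tag{2.3}$$
We will also use the formula for the area between the graph of a continuous convex function $f$ on $[x_0,x_1]$ and its chord:
$$a(f)=\frac12\int(x-x_0)(x_1-x)\,f''(dx). \tag{2.4}$$

**Proposition 4.** We have $J_*>\pi\sqrt\kappa$. Consequently $c>c_0$, and $\mathcal B$ is finite and nonempty.

*Proof.* For $t>0$ put $L(t)=\int_{\mathbb R}G(t\sqrt{1+s^2})\,ds$.

*Step 1: $J_*^2\ge\pi t^2L(t)$ for every $t$.* Let
$$h(s)=t\sqrt{1+s^2},\qquad x(s)=-\int_0^sG'(h),\qquad X=x(\infty).$$
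Consider the concave graph over $[-X,X]$ that has slope $-s$ at $x(s)$. Together with its reflection in its chord, it bounds a convex body. This body has area $a=\int(X^2-x^2)\,ds$ by (2.4), and perimeter $2t^{-1}\int hx'\,ds$. The isoperimetric inequality gives
$$\int hx'\,ds\ge t\sqrt{\pi a}.$$

Define $\mu>0$ by $2\mu^2a=t\sqrt{\pi a}$, and put $v(s)=U\big(\mu^2(X^2-x(s)^2)\big)$. Since $G$ is convex and $x'=-G'(h)$,
$$G(h)+hx'\le G(v)+vx'.$$
Integrating over $s$ gives $L(t)+2\mu^2a\le\mu^2a+J(\mu X)/\mu$. Therefore
$$J_*\ge\mu\big(L(t)+\mu^2a\big)\ge2\mu^2\sqrt{aL(t)}=t\sqrt{\pi L(t)}.$$

*Step 2: $t^2L(t)>\pi\kappa$ for some $t$.* By (2.3), the Mellin transform of $L$ is
$$\Psi(z)=\Phi(z)\,\frac{\sqrt\pi\,\Gamma((z-1)/2)}{\Gamma(z/2)}.$$
Its only singularity on the positive real axis is a simple pole at $2$, with residue $\pi\kappa$. Indeed, the pole of $\Gamma((z-1)/2)$ at $1$ is cancelled by the zero of $1/\zeta(z)$.

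Suppose that $L(t)\le\pi\kappa t^{-2}$ on $(0,1]$. For $\Re z>2$,
$$\int_0^1\big(\pi\kappa t^{-2}-L(t)\big)t^{z-1}dt=\frac{\pi\kappa}{z-2}-\Psi(z)+\int_1^\infty L(t)t^{z-1}dt .$$
The last integral is entire, so the right side is holomorphic at every real $z>0$.

Landau's theorem [17, Lemma 15.1] says that such a transform of a nonnegative function is singular at its abscissa of convergence. Hence the left side converges and is holomorphic throughout $\Re z>0$.

But $\Psi$ has a pole at every nontrivial zero $\rho$ of $\zeta$, since $\zeta(\rho+1)\zeta(\rho-1)\ne0$. This is a contradiction.

The two steps give $J_*>\pi\sqrt\kappa$. By (2.2), $\mathcal B$ is a nonempty compact subset of $(0,\infty)$. It is finite because $J$ is analytic and nonconstant. ∎

## 3. The upper bound

Write $q(r)$ for the denominator of a rational number $r$.

**Lemma 5.** Let $F\ge0$ be bounded, nonincreasing and integrable on $(s_0,\infty)$. For every $q\ge1$,
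$$\Big|\sum_{r>s_0,\ q(r)=q}F(r)-\varphi(q)\int_{s_0}^\infty F\,\Big|\le2\sqrt q\,\sup F .$$

*Proof.* For $d\mid q$, the number of multiples of $d/q$ in a bounded interval $I$ differs from $q|I|/d$ by at most $1$. By Möbius inversion, the number of $r\in I$ with $q(r)=q$ differs from $\varphi(q)|I|$ by at most the number of divisors of $q$. That number is at most $2\sqrt q$. Apply this to the intervals $\{F>y\}$ and integrate over $y$. ∎

Put $\Delta(t)=2\sum_q\sqrt q\,g(qt)$. Expanding $g$ shows that $\Delta(t)\ll t^{-3/2}$ for all $t>0$.

A *chain of width $w$* is a convex piecewise linear function $f$ on $[0,w]$ whose graph has its endpoints and corners in $\mathbb Z^2$. We identify chains that differ by an affine function with integer coefficients. The measure $f''$ records the jumps of the slope. We write $\langle V,f''\rangle=\int V(x)\,f''(dx)$.

**Proposition 6.** Let $V$ be continuous and concave on $[0,w]$, zero at the endpoints, and positive in between. Then
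$$\sum_f e^{-\langle V,f''\rangle}\le w^3\exp\Big(\int_0^wU(V(x))\,dx+2\Delta\big(U(\max V)\big)\Big),$$
where the sum is over all chains of width $w$.

*Proof.* Let $m$ be a maximum point of $V$. Put $u=U\circ V$ and $t=u(m)$. Then $u\ge t$, and $u$ is nondecreasing on $[m,w)$.

For each chain choose an edge whose projection $[x_-,x_+]$ contains $m$. Normalize the chain so that the slope $s_0$ of this edge lies in $[0,1)$. There are at most $w^3$ possible triples $(x_-,x_+,s_0)$. Fix one.

The sum $\langle V,f''\rangle$ splits into the contributions $E_+$ of the corners with $x\ge x_+$ and $E_-$ of those with $x\le x_-$. We claim that
$$\sum e^{-E_+}\le\exp\Big(\int_m^wu+\Delta(t)\Big), \tag{3.1}$$
where the sum is over the possible parts of the chain to the right of $x_+$. The proposition follows by multiplying (3.1) by its mirror image. If $x_+=w$, then (3.1) is trivial, so assume $x_+<w$.

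The right part is a sequence of primitive steps with slopes $s_0<r_1\le\dots\le r_k$. The $i$th step has horizontal length $q(r_i)$. Put
$$x_i=x_++\sum_{j\le i}q(r_j),\qquad x(s)=x_++\sum_{r_j\le s}q(r_j).$$
Then $x_k=w$, and
$$E_+=\int_{s_0}^{r_k}V(x(s))\,ds .$$

Now generate a random sequence of steps. Start at position $x_+$, and go through the rationals $r>s_0$ with $q(r)\le w$ in increasing order. At position $x$ and slope $r$, do the following.

- With probability $e^{-q(r)u(x)}$, take a step of slope $r$, move to $x+q(r)$, and stay at the slope $r$.
- Otherwise, pass to the next slope.

Stop when the position is at least $w$. The probability of producing exactly $r_1,\dots,r_k$ is
$$\exp\Big(-\sum_{i=1}^kq(r_i)u(x_{i-1})-\sum_{\substack{s_0<r<r_k\\ q(r)\le w}}g\big(q(r)u(x(r))\big)\Big).$$

The first sum is a lower Riemann sum for $\int_{x_+}^wu$, so it is at most $\int_m^wu$.

For each $q$, the function $s\mapsto g(q\,u(x(s)))$, extended by zero for $s\ge r_k$, is nonincreasing and at most $g(qt)$. By Lemma 5, the second sum is at most
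$$\int_{s_0}^{r_k}G\big(u(x(s))\big)\,ds+\Delta(t)=E_++\Delta(t).$$

So each right part is produced with probability at least $\exp\big(-E_+-\int_m^wu-\Delta(t)\big)$. These probabilities sum to at most $1$, which proves (3.1). ∎

### Proof of the upper bounds in Theorem 1

Let $P$ have large size $A$, with $i$ interior lattice points and $\partial$ boundary lattice points. We use three classical facts.

- Pick's formula: $\operatorname{area}P=i+\partial/2-1$.
- Scott's inequality [18]: $\partial\le2i+7$ if $i\ge1$.
- The inequality of Fejes Tóth and Makai [15]: the lattice width $w$ satisfies $w^2\le\frac83\operatorname{area}P$.

For each of the three sizes, they give $i\le A$, $\operatorname{area}P\le3A$ and $w\ll\sqrt A$.

After an equivalence,
$$P=\{(x,y):0\le x\le w,\ f_1(x)\le y\le-f_2(x)\}$$
for two chains $f_1,f_2$ of width $w$. Let $\ell_0,\ell_1\in\mathbb Z\cap[0,6A]$ be the lengths of the vertical sides, possibly zero. The data $(w,\ell_0,\ell_1,f_1,f_2)$ determine the class of $P$. Indeed, once a representative of $f_1$ is fixed, $f_2$ is determined by $f_2''$, $\ell_0$ and $\ell_1$.

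Since $\partial\le2w+\ell_0+\ell_1$, Pick's formula gives
$$a(f_1)+a(f_2)=\operatorname{area}P-\tfrac12w(\ell_0+\ell_1)\le A+w. \tag{3.2}$$

Put
$$n=(2A/J_*)^{1/3},\qquad b=\frac w{2n},\qquad V(x)=\frac{x(w-x)}{n^2}.$$
Then $2A/n^2=J_*n$ and $cA^{1/3}=3J_*n$. Moreover,
$$\langle V,f''\rangle=\frac{2a(f)}{n^2},\qquad\int_0^wU(V)=nJ(b),\qquad\Delta(U(b^2))\ll1+b^{3/2}.$$
By (3.2) and Proposition 6, the number of classes of size $A$ and lattice width $w$ is at most
$$A^{O(1)}e^{2(A+w)/n^2}\Big(\sum_fe^{-2a(f)/n^2}\Big)^2\le A^{O(1)}\exp\big(J_*n+2J(b)n+O(b^{3/2})\big). \tag{3.3}$$

By (2.2) and Proposition 4, there are $b_0,\delta_0>0$ such that $J(b)\le J_*-\delta_0$ for $b\ge b_0$.

For $b\le b_0$, the bound (3.3) is at most $A^{O(1)}e^{3J_*n}$. For $b>b_0$ it is exponentially smaller, because $w\ll\sqrt A$ implies $b^{3/2}\ll n^{3/4}$. Summing over $w$ gives
$$\log N(A)\le cA^{1/3}+O(\log A).$$

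If $P$ is centrally symmetric, then $f_1$ determines $f_2$, and $a(f_1)\le(A+w)/2$. The exponent in (3.3) is then halved, which gives the bound for $N^*(A)$. ∎

## 4. The lower bound

### 4.1 The optimal profile

Fix $b\in\mathcal B$ and put $t=U(b^2)$. For $0\le x<b$ let
$$s(x)=-y_b'(x)=-\int_0^xU'(b^2-\xi^2)\,d\xi .$$
Since $U'(y)=-1/y+O(1)$ near $0$, we have $s(x)=\frac1{2b}\log\frac1{b-x}+O(1)$. So the inverse function $x(s)$ is defined on $[0,\infty)$, and $b-x(s)$ decays exponentially. Put
$$h(s)=U\big(b^2-x(s)^2\big).$$
Then
$$h(0)=t,\qquad G(h)=b^2-x^2,\qquad x'=-G'(h),\qquad h'=2x.$$

We claim that
$$\int_0^\infty -hG'(h)\,ds=\frac{J_*}2,\qquad\int_0^\infty G(h)\,ds=\frac{J_*}4,\qquad\int_0^\infty(b-x)\,ds=\frac t2. \tag{4.1}$$
The first identity is the substitution $x=x(s)$. For the second, differentiate (2.1):
$$0=bJ'(b)=J_*+2\int_{-b}^b(b^2-x^2)U'(b^2-x^2)\,dx=J_*-4\int_0^\infty(b^2-x^2)\,ds .$$
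For the third, combine the first two and integrate by parts:
$$2\int_0^\infty(b+x)(b-x)\,ds=\frac{J_*}2=\int_0^\infty hx'\,ds=bt+2\int_0^\infty x(b-x)\,ds .$$

The third identity gives $h(s)=2bs+2\int_s^\infty(b-x)$. Hence
$$h(s)\ge\max(t,2bs),\qquad0\le h'\le2b. \tag{4.2}$$

### 4.2 A linear functional that controls the area

Let $n$ be a large real number, to be chosen later. Let $\omega:\mathbb Q_{>0}\to\mathbb Z_{\ge0}$ have finite support.

For each reduced fraction $r=p/q$, take $\omega(r)$ copies of the vector $(q,-p)$. Arranged in order of increasing $r$, these vectors form a concave lattice path from a point $(0,Y)$ to a point $(W,0)$. Let $Q(\omega)$ be the region between this path and the coordinate axes. Define
$$e_r=q(r)\,h(r/n),\qquad H(\omega)=\sum_r\omega(r)e_r .$$
By (4.2),
$$W\le H/t,\qquad Y\le nH/(2b). \tag{4.3}$$

The next lemma is a case of Minkowski's mixed area inequality. We give a direct proof.

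**Lemma 7.** $\operatorname{area}Q(\omega)\le nH(\omega)^2/(2J_*)$.

*Proof.* On bounded integrable functions on $[0,\infty)$, consider the symmetric bilinear form
$$B(\lambda_1,\lambda_2)=\frac12\Big(\lambda_1(0)\int\lambda_2+\lambda_2(0)\int\lambda_1-\int\lambda_1\lambda_2\Big).$$
Let
$$\lambda(s)=n^{-1}\sum_{r>ns}\omega(r)q(r),\qquad\lambda_*(s)=b-x(s).$$
The steps with $r\le ns$ end at abscissa $W-n\lambda(s)$, and $W=n\lambda(0)$. Computing the area as $\int x\,|dy|$ along the path gives
$$\operatorname{area}Q(\omega)=\frac n2\int_0^\infty\big(W^2-(W-n\lambda)^2\big)\,ds=n^3B(\lambda,\lambda).$$
Since $h'=2x$, we also have $H=n\big(t\lambda(0)+2\int x\lambda\big)$. Then (4.1) gives
$$B(\lambda,\lambda_*)=\frac H{4n},\qquad B(\lambda_*,\lambda_*)=\frac{J_*}8 .$$

The quadratic $\theta\mapsto B(\lambda-\theta\lambda_*,\lambda-\theta\lambda_*)$ has positive leading coefficient. It is nonpositive at $\theta=\lambda(0)/b$, because $\lambda-\theta\lambda_*$ then vanishes at $0$. So its discriminant is nonnegative:
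$$B(\lambda,\lambda)\,B(\lambda_*,\lambda_*)\le B(\lambda,\lambda_*)^2 .$$
This is the assertion. ∎

### 4.3 Counting paths

Let the $\omega(r)$ be independent, with $\mathbb P(\omega(r)=k)=(1-e^{-e_r})e^{-ke_r}$ for $k\ge0$. Lemma 5 and (4.2) give
$$\sum_re^{-e_r/2}\ll n. \tag{4.4}$$
In particular, $\omega$ has finite support almost surely. Each $\omega$ has probability $e^{-H(\omega)-F}$, where $F=\sum_rg(e_r)$.

Apply Lemma 5 to the functions $g(y)$ and $y/(e^y-1)$, evaluated at $y=q\,h(s/n)$. Both are decreasing in $s$. Since $h\ge t$, the errors sum over $q$ to $O(1)$. With (4.1) we obtain
$$F=\tfrac14J_*n+O(1),\qquad\mathbb EH=\tfrac12J_*n+O(1). \tag{4.5}$$

Since $e_r\ge t$, the second and third absolute central moments of $e_r\omega(r)$ are $O(e^{-e_r/2})$. By (4.4), their sums are $O(n)$. The integers $r\le n$ alone contribute $\gg n$ to the variance of $H$. So $\operatorname{Var}H\asymp n$.

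By the Berry–Esseen theorem for independent summands, the distribution function of $(H-\mathbb EH)/\sqrt{\operatorname{Var}H}$ is within $O(n^{-1/2})$ of the standard normal one. Hence, for a sufficiently large constant $D$ and all large $n$,
$$\mathbb P(\mathbb EH-D\le H\le\mathbb EH)\ge2n^{-1/2}.$$

Put $S=\lceil2b^{-1}n\log n\rceil$. By (4.2) and (4.4), the probability that $\omega(r)>0$ for some $r\ge S$ is at most
$$e^{-bS/n}\sum_re^{-e_r/2}\ll n^{-1}.$$

Thus the set of $\omega$ that are supported in $(0,S)$ and satisfy $\mathbb EH-D\le H\le\mathbb EH$ has probability at least $n^{-1/2}$. By (4.5), it has $\gg n^{-1/2}e^{3J_*n/4}$ elements.

By (4.3), the pair $(W,Y)$ takes $O(n^3)$ values on this set. So there is a subset $\Omega$ on which $(W,Y)$ is constant, such that
$$|\Omega|\gg n^{-7/2}e^{3J_*n/4},\qquad W\ll n,\qquad Y\ll n^2. \tag{4.6}$$
By Lemma 7, every $\omega\in\Omega$ satisfies $\operatorname{area}Q(\omega)\le J_*n^3/8+O(n^2)$.

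### 4.4 Polygons of size exactly $A$

Take any ordered quadruple of elements of $\Omega$, and reflect the four regions $Q(\omega)$ into the four quadrants. Their union is a convex lattice polygon $P$, and distinct quadruples give distinct polygons.

Let $P'$ be the Minkowski sum of $P$ and the segment from $-(1,S)$ to $(1,S)$. It has horizontal extent $w=2W+2$ and no vertical edges. Its upper boundary starts with an edge of integer slope $S$ and horizontal length $2$.

The area of $P'$ exceeds that of $P$ by $O(SW+Y)$. It has at most $2w$ boundary lattice points. So for each of the three sizes,
$$\operatorname{size}P'\le\tfrac12J_*n^3+O(n^2\log n).$$
Choose $n=(2A/J_*)^{1/3}-C\log A$, with $C$ a sufficiently large constant. Then
$$A-\operatorname{size}P'\ge8w^2.$$

Measure $x$ from the left end of $P'$, and raise the upper boundary by
$$\alpha+\beta\min(x,j),\qquad\alpha,\beta\in\mathbb Z_{\ge0},\quad j\in\{1,2\}.$$
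The result $P''$ is again a convex lattice polygon. The increments are as follows.

| Quantity | $j$ | Increment |
|---|---|---|
| twice the area | 1 | $2w\alpha+(2w-1)\beta$ |
| lattice points | 1 | $(w+1)\alpha+w\beta$ |
| interior lattice points | 2 | $(w-1)\alpha+(2w-3)\beta$ |

In each row the two coefficients are coprime and at most $2w$, so every integer $\ge4w^2$ is an increment. We can therefore make the size of $P''$ exactly $A$, with $\alpha,\beta\le2A$.

The triple $(P'',\alpha,\beta)$ determines $P$. All the polygons $P''$ lie in one square of side $A^{O(1)}$. An affine map is determined by the images of three vertices, so each equivalence class has at most $A^{O(1)}$ members in that square. By (4.6),
$$N(A)\ge A^{-O(1)}|\Omega|^4\ge\exp\big(cA^{1/3}-O(\log A)\big).$$

For $N^*(A)$, use the same element of $\Omega$ in opposite quadrants, and lower the bottom boundary symmetrically when raising the top. All polygons are then symmetric about the origin, and the increments in the table double.

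A polygon symmetric about the origin has integer area, and odd numbers of lattice points and of interior lattice points. So every large admissible $A$ is reached, and $N^*(A)\ge A^{-O(1)}|\Omega|^2$. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

We use the representatives and notation of Section 3, so that $n=(2A/J_*)^{1/3}$ and $b=w/(2n)$. Call a family of classes *negligible* if it has $O(e^{(3J_*-\delta)n})$ members for some $\delta>0$. By Theorem 1, it suffices to show that the exceptional classes are negligible. Fix a small $\eta>0$.

**Width.** By (3.3), the classes with $\operatorname{dist}(b,\mathcal B)>\eta$ are negligible. From now on $b$ lies in a fixed compact subset of $(0,\infty)$.

**Vertical sides.** If $\ell_0+\ell_1>\eta n^2$, then (3.2) gives $a(f_1)+a(f_2)\le A-b\eta n^3$. This gains a factor $e^{-2b\eta n}$ in (3.3), so these classes are negligible.

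**The chains.** Put $\xi=2x/w-1\in[-1,1]$. For a chain $f$ define
$$\hat f(\xi)=n^{-2}(\text{chord of }f-f)(x),$$
and put $\hat y_b(\xi)=y_b(b\xi)$. Let $\psi$ be a polynomial with $\psi(\pm1)=0$. For small $|\theta|$, Proposition 6 applies to
$$V=b^2(1-\xi^2)+\theta\psi(\xi).$$
Integration by parts gives
$$\langle V,f''\rangle=\frac{2a(f)}{n^2}-\frac{\theta n}b\int_{-1}^1\hat f\,\psi''.$$

We have $|\psi|\ll1-\xi^2$, and $y^2U''(y)$ is bounded on bounded sets. Also $\hat y_b''=b^2U'(b^2(1-\xi^2))$. Taylor's formula and integration by parts therefore give
$$\int_0^wU(V)\,dx=nJ(b)+\frac{\theta n}b\int_{-1}^1\hat y_b\,\psi''+O(\theta^2n).$$

Writing $D_\psi(f)=\int(\hat f-\hat y_b)\psi''$, we obtain
$$\sum_f\exp\Big(-\frac{2a(f)}{n^2}+\frac{\theta n}bD_\psi(f)\Big)\le A^{O(1)}\exp\big(J_*n+O(\theta^2n)\big).$$
Take $\theta$ of either sign and small compared with $\eta$, and use this bound for one of the two sums in (3.3). It follows that the classes with $|D_\psi(f_1)|>\eta$ or $|D_\psi(f_2)|>\eta$ are negligible.

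**From moments to uniform distance.** Every polynomial is of the form $\psi''$, so the last step controls any fixed moment of $\hat f_i-\hat y_b$.

Suppose that a sequence of concave functions on $[-1,1]$, vanishing at $\pm1$, has all its moments converging to those of some $\hat y_{b_*}$. Then it converges uniformly to $\hat y_{b_*}$. Indeed, the functions are bounded by their integrals, so they are locally equicontinuous on $(-1,1)$. Every subsequential limit has the moments of $\hat y_{b_*}$, and so equals it. Near each endpoint the functions are eventually monotone, which gives uniformity there as well.

The set $\mathcal B$ is finite, and $\hat y_b$ depends continuously on $b$. So finitely many $\psi$ and a small enough $\eta$ force $\hat f_1$ and $\hat f_2$ to be as close as we wish to $\hat y_{b_*}$, where $b_*$ is the point of $\mathcal B$ nearest to $b$.

Finally, an integer shear puts the slope of the chord of $f_1$ in $[0,1)$. That chord then rises by $O(n)=o(n^2)$, and the upper chord lies within $\eta n^2$ of it. After an integer translation, $P$ has the required properties. ∎

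## 6. The numerical bound in Theorem 2

The inequality $c>c_0$ was proved in Proposition 4. Put $\varepsilon_0=5\cdot10^{-6}$ and $\kappa'=\kappa+\varepsilon_0$. We will prove $J_*^2\le\pi^2\kappa'$. This gives
$$c\le c_0(1+\varepsilon_0/\kappa)^{1/3}<c_0+2\cdot10^{-5}.$$

**Lemma 8.** There is an integrable function $R$ on $(0,\infty)$ such that:

1. $G(u)\le\kappa'u^{-2}+R(u)$ for all $u>0$;
2. $R$ is decreasing on $(0,2]$ and negative on $(2,\infty)$;
3. $\int_0^\infty R\le0$.

*Proof that $J_*^2\le\pi^2\kappa'$, assuming the lemma.* Take $b,t,h$ as in Section 4.1. We first show that $\int_0^\infty R(h)\,ds\le0$.

If $R(t)\le0$, this is clear from property 2. Otherwise the negative part $R_-$ vanishes on $(0,t]$. The positive part $R_+$ is nonincreasing, so (4.2) gives
$$2b\int R_+(h)\,ds\le\int R_+,\qquad2b\int R_-(h)\,ds\ge\int R_-(h)h'\,ds=\int R_- .$$
Property 3 now gives the claim. By (4.1) and property 1,
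$$J_*\le4\kappa'\int_0^\infty h^{-2}ds .$$

By (2.4) and (4.1), the body $2K_b$ has area $2J_*$. Its support function at $(s,1)$, for $s\ge0$, has derivative $2x(s)$ and initial value $2y_b(0)=2\int(b-x)\,ds=t$. So this support function equals $h(s)$, and the polar body has area $2\int_0^\infty h^{-2}ds$.

The Blaschke–Santaló inequality says that the product of these two areas is at most $\pi^2$. Hence $J_*^2\le4\kappa'J_*\int_0^\infty h^{-2}ds\le\pi^2\kappa'$. ∎

*Proof of Lemma 8.* Write $z=\sigma+i\tau$ and $T(z)=\zeta(z+1)\zeta(z-1)/\zeta(z)$. The functional equation of $\zeta$ gives
$$\Phi(z)=\Gamma(z)T(z)=(2\pi)^z\,\frac{(1-z)\cos(\pi z/2)}{2z\sin^2(\pi z/2)}\,T(1-z). \tag{6.1}$$

We use two standard facts about the nontrivial zeros $\rho$ of $\zeta$, with ordinates $\gamma$. First, $|\gamma|>14$. Second, $\sum_\rho\Re(1/\rho)=0.02309\ldots$ [14, Ch. 12]. By the symmetry $\rho\mapsto1-\bar\rho$, the latter sum is at least $\sum_{\gamma>0}(1+\gamma^2)^{-1}$. Hence
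$$\sum_{\gamma>0}\gamma^{-2}<0.0233 .$$

Let $\mathcal C$ be the polygonal contour through
$$2-i\infty,\quad2-12i,\quad-3-12i,\quad-3+12i,\quad2+12i,\quad2+i\infty.$$
Let $\mathcal C_0$ be its segment on $\sigma=-3$, and let $\mathcal C_1$ be the rest. The poles of $\Phi$ between $\mathcal C$ and the line $\sigma=3$ are $2$, $0$ and $-2$.

*Step 1: the contribution of $\mathcal C_1$.* We show that
$$\frac1{2\pi}\int_{\mathcal C_1}|\Phi(z)|\,2^{2-\sigma}|dz|<\varepsilon_0. \tag{6.2}$$

Let $\Lambda(z)=z(z-1)\pi^{-z/2}\Gamma(z/2)\zeta(z)$. Then
$$\frac{\zeta(z-1)}{\zeta(z)}=\frac{\Lambda(z-1)}{\Lambda(z)}\cdot\frac{z\,\Gamma(z/2)}{\sqrt\pi\,(z-2)\,\Gamma((z-1)/2)}. \tag{6.3}$$
Hadamard's product gives
$$\Big|\frac{\Lambda(z-1)}{\Lambda(z)}\Big|^2=\prod_\rho\Big(1+\frac{1-2(\sigma-\Re\rho)}{|z-\rho|^2}\Big).$$

Let $\tau=12$ and $\frac12\le\sigma\le4$. We have
$$\sum_\rho|z-\rho|^{-2}\le50\sum_{\gamma>0}\gamma^{-2}<1.165 ,$$
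so the first factor in (6.3) has modulus at most $e^{1.165}<3.21$. By Stirling's formula, the second factor has modulus less than $1.5$. Also $|\zeta(z+1)|\le\zeta(3/2)<2.62$. Thus $|T(z)|<13$ on this segment and on its complex conjugate.

Now let $\sigma=2$ and $\tau\ge12$. The first factor in (6.3) has modulus at most $1$. The identity $|\Gamma(1+iy)/\Gamma(\frac12+iy)|^2=y\coth\pi y$ then gives $|T(z)|\le\frac12\sqrt\tau$.

Finally, $|\Gamma(2+i\tau)|^2=\pi\tau(1+\tau^2)/\sinh\pi\tau$, so $|\Gamma(2+12i)|<7\cdot10^{-7}$. We bound the integral of $|\Phi|2^{2-\sigma}$ over the upper half of $\mathcal C_1$ in three pieces.

- On $\tau=12$, $\frac12\le\sigma\le2$, the function $|\Gamma(z)|2^{2-\sigma}$ increases with $\sigma$. This piece contributes at most $1.5\cdot13\cdot7\cdot10^{-7}<1.37\cdot10^{-5}$.
- On $\tau=12$, $-3\le\sigma\le\frac12$, formula (6.1) bounds the contribution by
$$13\cdot0.53\cdot\frac{\cosh6\pi}{\sinh^26\pi}\int_{-3}^{1/2}4\pi^\sigma d\sigma<6\cdot10^{-7}.$$
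- On $\sigma=2$, $\tau\ge12$, the logarithmic derivative of $\sqrt\tau\,|\Gamma(2+i\tau)|$ is less than $-1.4$. This piece contributes at most $\frac12\sqrt{12}\cdot7\cdot10^{-7}/1.4<9\cdot10^{-7}$.

So the left side of (6.2) is less than $1.52\cdot10^{-5}/\pi<\varepsilon_0$.

*Step 2: definition of $R$, and property 1.* For $0<u\le2$ let
$$R(u)=\sum_{z_0\in\{0,-2\}}\operatorname*{Res}_{z=z_0}\Phi(z)u^{-z}+\frac1{2\pi i}\int_{\mathcal C_0}\Phi(z)u^{-z}dz .$$
For $u>2$ let $R(u)=G(u)-\kappa'u^{-2}$. This function is integrable, since it has only a logarithmic singularity at $0$.

Move the line of Mellin inversion in (2.3) from $\sigma=3$ to $\mathcal C$. The pole at $2$ contributes $\kappa u^{-2}$. For $u\le2$ we have $u^{-\sigma}\le2^{2-\sigma}u^{-2}$ on $\mathcal C_1$, so (6.2) gives property 1.

*Step 3: property 2.* Let $v=u/(2\pi)\le1/\pi$. Computing the residues from (6.1) gives
$$-uR'(u)=\frac16-\frac{\zeta(4)}{\zeta(3)}\,v^2\Big(\log\frac1v+k\Big)+\frac1{2\pi i}\int_{\mathcal C_0}z\Phi(z)u^{-z}dz,$$
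where
$$k=-\frac13-\frac{\zeta'}{\zeta}(2)+\frac{\zeta'}{\zeta}(3)-\frac{\zeta'}{\zeta}(4)=0.135\ldots$$

The subtracted term increases with $v$ on $(0,1/\pi]$, and is less than $0.117$ at $v=1/\pi$. By (6.1), the last term has modulus at most
$$\frac{\zeta(3)\zeta(4)\zeta(5)\,v^3}{4\pi}\int_{\mathbb R}(4+|\tau|)\frac{|\sinh(\pi\tau/2)|}{\cosh^2(\pi\tau/2)}\,d\tau=\frac{5\,\zeta(3)\zeta(4)\zeta(5)}{\pi^2}\,v^3<0.023 .$$
Since $0.117+0.023<1/6$, the function $R$ decreases on $(0,2]$.

For $u\ge2$, each function $u^2e^{-mu}$ with $m\ge1$ decreases, and hence so does $u^2G(u)$. Since $G(2)<0.18<\kappa/4$, we get $R<0$ on $(2,\infty)$.

*Step 4: property 3.* Start from
$$\int_2^\infty G=\frac1{2\pi i}\int_{\sigma=3}\Phi(z)\frac{2^{1-z}}{z-1}\,dz$$
and move the line to $\mathcal C$. There is no pole at $1$, because $\Phi(1)=0$. The pole at $2$ contributes $\kappa/2$.

For $\sigma<1$ we have $2^{1-z}/(z-1)=-\int_0^2u^{-z}du$. So the other two poles and $\mathcal C_0$ together contribute $-\int_0^2R$. By (6.2), the contribution of $\mathcal C_1$ has modulus at most $\varepsilon_0/24$. Therefore
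$$\int_0^\infty R=\int_0^2R+\int_2^\infty G-\frac{\kappa'}2\le\frac{\varepsilon_0}{24}-\frac{\varepsilon_0}2<0 .$$
This proves Lemma 8, and with it Theorem 2. ∎
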